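\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\bbR{{\mathbb R}}
\newcommand\scri{{\mathcal I}}
\newcommand\calA{{\mathcal A}}
\newcommand\calJ{{\mathcal J}}
\newcommand\calR{{\mathcal R}}
\newcommand\ol{\overline}
\newcommand\D{\nabla}
\newcommand\e{\epsilon}
\newcommand\ric{\operatorname{Ric}}
\newcommand\hess{\operatorname{Hess}}

\begin{document}
\title[Extremal surfaces and entropy inequalities]
{Uniqueness of extremal surfaces and a counterexample to the covariant holographic entropy cone conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Ryu--Takayanagi formula \cite{RT} expresses the entropy $S(A)$ of a region $A$ in the conformal boundary of a static, asymptotically anti-de Sitter spacetime as the area of a minimizing hypersurface in a static slice. Cutting and pasting minimizers yields linear inequalities among these entropies, such as strong subadditivity \cite{HT} and monogamy of mutual information \cite{HHM}. The set of all such inequalities defines the \emph{holographic entropy cone} \cite{B+}. In a general spacetime, Hubeny, Rangamani and Takayanagi \cite{HRT} replace the minimizer by the \emph{extremal} surface of least area, where extremal means spacelike, of codimension two, and with zero mean curvature vector. It has been conjectured that, under the null energy condition, these areas obey all the static inequalities; see \cite{GG1,GG2,GHH}. In this paper we show that the conjecture is false in every spacetime dimension at least four (Theorem~\ref{th:main}). The examples involve five regions, obey the dominant energy condition, and are arbitrarily $C^2$ close to anti-de Sitter space.

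There was considerable evidence for the conjecture. Wall \cite{W} extended strong subadditivity and monogamy to extremal surfaces, which by \cite{B+} settles the case of at most four regions. Rota and Weinberg \cite{RW} showed that his method does not reach the further inequalities for five regions. Czech and Dong \cite{CD} obtained all the inequalities for three-dimensional spacetimes; see \cite{GG1} for the role of the topology. Grado-White, Grimaldi, Headrick and Hubeny \cite{GG2} reduced the conjecture to a conjectural property of timelike hypersurfaces. The work closest to ours is that of Grimaldi, Headrick and Hubeny \cite{GHH}. They placed the regions on a light cone, where the vacuum saturates the inequalities, perturbed the metric, and found no violation. To our knowledge the general question has remained open.

The inequality we consider is a conditional form of Ingleton's inequality \cite{I}. Let $A_0,\dots,A_4$ be disjoint regions in a Cauchy surface of the boundary. For $I\subset\{1,2,3,4\}$ put $A(I)=A_0\cup\bigcup_{k\in I}A_k$ and $S_I=S(A(I))$, and define coefficients $c_I\in\{0,\pm1\}$ by
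\begin{equation}\label{eq:J}
\begin{split}
\calJ=\sum_I c_IS_I={}&S_{13}+S_{14}+S_{23}+S_{24}+S_{34}\\
&-S_3-S_4-S_{12}-S_{134}-S_{234}.
\end{split}
\end{equation}
Then $\calJ\ge0$ on the holographic entropy cone (Lemma~\ref{le:cut}). As in \cite{GHH} we perturb a configuration which is saturated, in our case to leading order, but we use both null directions at once. We take $A_0$ to be a hemisphere. The regions $A_1,A_2$ push its edge a little along the future outgoing null normal, and $A_3,A_4$ push it along the past outgoing one. The surface belonging to $S_{34}$ then enters a part of spacetime which the other nine avoid, and its area can be lowered there without violating the energy condition.

A perturbative construction produces \emph{some} extremal surfaces, whereas entropy is defined by the least among \emph{all} of them. We close this gap with Galloway's maximum principle for $C^0$ null hypersurfaces \cite{G}. It shows that an extremal surface belonging to a suitable sweepout has no competitor (Theorem~\ref{th:unique}). Sweeping by null barriers goes back to \cite{W,EW,HHLR}. With Galloway's theorem it requires neither a generic condition nor smoothness of the barriers.

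Section 2 contains the uniqueness theorem. In Section 3 we construct extremal surfaces in spacetimes close to anti-de Sitter space, and in Section 4 we give the counterexample. We use \cite{ON} for causal theory and \cite{GT} for elliptic theory.

\section{A uniqueness theorem for extremal surfaces}
\subsection{Asymptotically anti-de Sitter spacetimes}

Fix $m\ge2$. Anti-de Sitter space is $M=\bbR\times\bbR^{m+1}$ with the metric
$$
g_0=-(1+r^2)\,dt^2+(1+r^2)^{-1}dr^2+r^2g_{S^m}.
$$
The metric $(1+r^2)^{-1}g_0$ extends to the Lorentzian product $\ol M$ of $\bbR$ with a closed unit hemisphere. Its boundary is $\scri=\bbR\times S^m$.

We shall mostly use a second description. Let $(H,g_H)$ be hyperbolic $m$-space, fix $o\in H$, and set $V=\cosh d(o,\cdot)$. Then $M=\bbR\times(-\frac\pi2,\frac\pi2)\times H$, with coordinates $(t,x,z)$, and
\begin{equation}\label{eq:warp}
g_0=V^2q+g_H,\qquad q=\frac{-dt^2+dx^2}{\cos^2x},\qquad 1+r^2=\frac{V^2}{\cos^2x}.
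\end{equation}
The metric $V^{-2}g_H$ is that of an open hemisphere, whose closure we denote by $\ol H$. The points $(t,x,z)$ with $z\in\ol H$ fill out $\ol M$, except for the two lines $x=\pm\frac\pi2$ in $\scri$. Let $P_\pm$ be the points of these lines with $t=0$.

\begin{Def}
A smooth Lorentzian metric $g$ on $M$ is \emph{admissible} if
\begin{enumerate}
\item it is independent of $t$ outside a compact set, and for large $r$ it is a Schwarzschild--anti-de Sitter metric in standard coordinates,
\item $\partial_t$ is timelike, and every $g$-causal vector is $g_0$-causal, and
\item $\ric(X,X)\ge0$ for all null vectors $X$.
\end{enumerate}
\end{Def}

For such a metric, $(1+r^2)^{-1}g$ extends smoothly to $\ol M$, and all causal notions will refer to this extension. As in any spacetime with timelike boundary, the relation $\ll$ is open, and $p\le p'\ll p''$ or $p\ll p'\le p''$ implies $p\ll p''$; see \cite{AFS}. By (2), causal curves parameterized by $t$ project to $1$-Lipschitz curves in the hemisphere. Hence the relation $\le$ is closed, and two points of $\scri$ which are causally related in $\ol M$ are causally related in $\scri$. By (1), $|\dot r|$ is bounded near $\scri$ along an affinely parameterized null geodesic. So a null geodesic of $M$ with an end point on $\scri$ is complete in that direction.

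\begin{Def}
An \emph{anchored extremal surface} is a smooth, properly embedded, spacelike $m$-dimensional submanifold $\Gamma\subset M$ with zero mean curvature vector, which has compact closure $\ol\Gamma$ in $\ol M$ and has no compact component. We write $\partial\Gamma=\ol\Gamma\cap\scri$.
\end{Def}

Compact components would only add area, so they play no role in the definition of entropy. We assume nothing about the topology of $\Gamma$ or its regularity at $\scri$.

\subsection{The maximum principle and uniqueness}

The null mean curvature $\theta$ of a null hypersurface is always taken with respect to future directed generators. By the Raychaudhuri equation and the null energy condition, $\theta$ is nonincreasing along affinely parameterized generators.

A \emph{$C^0$ past null hypersurface} is a locally achronal topological hypersurface ruled by null geodesics which are past inextendible in it. It has $\theta\le0$ \emph{in the support sense} if, for each of its points $p$ and each $\eta>0$, some smooth null hypersurface through $p$ lies locally on its future side and has $\theta(p)\le\eta$. Here null vectors are normalized by an auxiliary Riemannian metric. The following is a special case of Theorem 3.4 of \cite{G}, together with the time dual of Lemma 4.2 there.

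\begin{thm}[Galloway]\label{th:G}
\mbox{}
\begin{enumerate}
\item Let $N_1$ be a smooth null hypersurface with $\theta\ge0$, and let $N_2$ be a $C^0$ past null hypersurface with $\theta\le0$ in the support sense. If they meet at $p$, and $N_2$ lies on the future side of $N_1$ near $p$, then they coincide near $p$.
\item Under the null energy condition, an achronal $C^0$ past null hypersurface with past complete generators has $\theta\le0$ in the support sense.
\end{enumerate}
\end{thm}

We apply this to obtain a uniqueness criterion.

\begin{thm}\label{th:unique}
Let $g$ be admissible. For $s\in\bbR$ let
$$
\Sigma_s=\{(t_s(z),x_s(z),z):z\in H\}
$$
be anchored extremal surfaces, where $(s,z)\mapsto(t_s(z),x_s(z))$ is continuous on $\bbR\times\ol H$. Suppose that
\begin{enumerate}
\item $\ol\Sigma_s$ shrinks to $P_\pm$ as $s\to\pm\infty$, and
\item no point of $\partial\Sigma_0$ is causally related to $P_\pm$, or to a point of $\partial\Sigma_s$ with $s\ne0$.
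\end{enumerate}
Then $\Sigma_0$ is the only anchored extremal surface with boundary $\partial\Sigma_0$.
\end{thm}

The proof uses two lemmas, in which $g$ is admissible and $\Gamma$ is an anchored extremal surface.

\begin{lem}\label{le:open}
Let $K$ be a point of $\scri$ or the closure of an anchored extremal surface. If $\Gamma\cap I^+(K)=\emptyset$, then $(\Gamma\setminus K)\cap J^+(K)$ is open in $\Gamma$.
\end{lem}

\begin{proof}
Let $c$ be a causal curve from $K$ to $p\in\Gamma\setminus K$. Since $\Gamma$ misses $I^+(K)$, the final portion of $c$ in $M$ is a null geodesic which meets $\Gamma$ orthogonally. Extend its tangent at $p$ to a null normal field of $\Gamma$ near $p$, and follow the corresponding geodesics a short way into the past. This gives a smooth null hypersurface $N_1\subset J^-(\Gamma)$. Its null mean curvature tends to zero at $\Gamma$, so $\theta\ge0$ on $N_1$. Choose $p_1\in N_1$ on $c$, slightly before $p$.

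We claim that there is a $C^0$ past null hypersurface $N_2\subset J^+(K)$ through $p_1$ with $\theta\le0$ in the support sense. Suppose first that $c$ lies in $M$. Then $c$ is a null geodesic normal to the extremal surface $K\cap M$, with no focal point before $p$. The neighboring null normal geodesics form a smooth null hypersurface $N_2$ near $p_1$, on which $\theta\le0$.

Suppose next that $c$ meets $\scri$ at a point $p_0$. Let $N_2$ be the achronal boundary
$$
M\cap\partial I^+(p_0)=M\cap\big(J^+(p_0)\setminus I^+(p_0)\big),
$$
which contains $p_1$. Each point of $N_2$ is reached from $p_0$ by a causal curve. The final portion of that curve in $M$ is a null geodesic in $N_2$ which issues from $\scri$, and is therefore past complete. Part (2) of Theorem~\ref{th:G} now gives the claim.

No point of $N_2$ lies in $I^-(N_1)$, for then $\Gamma$ would meet $I^+(K)$. By part (1) of Theorem~\ref{th:G}, $N_1=N_2$ near $p_1$. Thus all generators of $N_1$ close to $c$ meet $J^+(K)$ before they arrive at $\Gamma$, and $J^+(K)$ contains a neighborhood of $p$ in $\Gamma$.
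\end{proof}

\begin{lem}\label{le:wedge}
If $p\in\scri$ is causally related to no point of $\partial\Gamma$, then it is causally related to no point of $\ol\Gamma$.
\end{lem}

\begin{proof}
Suppose $J^+(p)$ meets $\ol\Gamma$. Move $p$ to the future along $\partial_t$, up to the last point $p'$ for which $Z=J^+(p')\cap\ol\Gamma$ is nonempty. This point exists because $\le$ is closed and $\ol\Gamma$ is compact. Since $\ll$ is open, $\Gamma$ misses $I^+(p')$. The compact set $Z$ misses $\partial\Gamma$ by hypothesis, and is open in $\Gamma$ by Lemma~\ref{le:open}. So $\Gamma$ has a compact component, a contradiction. The argument for $J^-(p)$ is time dual.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
Let $\partial\Gamma=\partial\Sigma_0$. We first show that for $s>0$ no point of $\ol\Gamma$ is causally related to a point of $\ol\Sigma_s$. This holds for large $s$, by (1) and Lemma~\ref{le:wedge} applied to $P_+$. If it fails for some $s>0$, let $s_0$ be the largest such value and put $\Sigma=\Sigma_{s_0}$. No timelike curve joins $\ol\Gamma$ and $\ol\Sigma$, because $\ll$ is open. By (2) and Lemma~\ref{le:wedge} applied to $\Sigma$, the nonempty compact set
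$$
Z=\ol\Gamma\cap\big(J^+(\ol\Sigma)\cup J^-(\ol\Sigma)\big)
$$
misses $\partial\Gamma$. We obtain a contradiction by showing that $Z$ is open in $\Gamma$. At points not on $\Sigma$ this follows from Lemma~\ref{le:open} and its time dual.

Consider then $p\in\Gamma\cap\Sigma$. Near $p$ choose smooth functions $u,v$ with past directed null gradients, whose zero sets are the two null hypersurfaces through $\Sigma$. Points near $p$ with $uv>0$ are timelike related to $\Sigma$, so $uv\le0$ on $\Gamma$. If $(t,x,z)\in\Gamma$ and $s>s_0$, then $x\ne x_s(z)$, since the $t$-lines are timelike. By (1) and continuity,
\begin{equation}\label{eq:side}
x<x_s(z).
\end{equation}
Hence $\Gamma$ lies weakly on one side of the timelike hypersurface $x=x_{s_0}(z)$. Near $p$ this hypersurface has an equation $u=fv$ with $f>0$. Interchanging $u$ and $v$ if necessary, we conclude that $u\le0\le v$ on $\Gamma$ near $p$.

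The null mean curvature of $\{v=0\}$ with respect to $-\D v$ is $-\Box v$. It vanishes on $\Sigma$, so $\Box v\le0$ on $\{v=0,\,u\le0\}$. It follows that $\Box v\le Cv$ on $\{u\le0\le v\}$ near $p$. As $v|_\Gamma$ has a minimum at $p$, we may choose null normal fields $l,\underline l$ of $\Gamma$ with $g(l,\underline l)=-1$ and with $l$ parallel to $\D v$ at $p$. Write
$$
\D v=f_1l+f_2\underline l+\D^\Gamma v.
$$
Then $f_1\ne0$ near $p$, and $2f_1f_2=|\D^\Gamma v|^2$. Since $\hess v(\D v,\cdot)=0$, we get $|\hess v(l,\underline l)|\le C|\D^\Gamma v|$. Because $\Gamma$ is extremal,
$$
\Delta_\Gamma v=\Box v+2\hess v(l,\underline l)\le C\big(v+|\D^\Gamma v|\big).
$$
By Hopf's maximum principle, $v=0$ on $\Gamma$ near $p$. A neighborhood of $p$ in $\Gamma$ thus lies in $\{v=0,\,u\le0\}\subset J^-(\Sigma)$, and $Z$ is open.

This proves the assertion for $s>0$, and the case $s<0$ is the same. In particular \eqref{eq:side} holds on $\Gamma$ for all $s>0$, and the reverse inequality holds for all $s<0$. Hence $x=x_0(z)$ on $\Gamma$. Letting $s\to0$ also shows that no timelike curve joins $\Gamma$ and $\Sigma_0$, so $t=t_0(z)$ on $\Gamma$. Thus $\Gamma$ is an open and closed subset of $\Sigma_0$, and equals it.
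\end{proof}

\section{Extremal graphs near anti-de Sitter space}
\subsection{The extremal surface operator}

Introduce Fermi coordinates $y=(\tau,\sigma)$ for $q$ along the geodesic $t=0$:
$$
\sin\tau=\frac{\sin t}{\cos x},\qquad \cos\tau\sinh\sigma=\tan x,\qquad q=-d\tau^2+\cos^2\tau\,d\sigma^2.
$$
We use them only for $|\tau|\le1$. Translations in $\sigma$ are isometries of $g_0$.

We call $g=g_0+h$ \emph{$\kappa$-close} to $g_0$ if
$$
(1+r^2)\big(|h|+|\D h|+|\D^2h|\big)\le\kappa.
$$
Here the connection is that of $g_0$, and norms are taken in the Riemannian metric $g_0+2(1+r^2)dt^2$. Let $D$ be the difference of the connections of $g$ and $g_0$. We use the frame formed by $e_A=V^{-1}\partial/\partial y^A$ and an orthonormal frame $e_i$ of $H$, with dual frame $e^A,e^i$. The $g_0$-inner product of $e_\tau$ with the unit vector along $\partial_t$ is $-\cos t/\cos\tau$, which is bounded. The components of $\D_{e_A}e_B$ and $\D_{e_A}e_i$ are bounded, as are their $y$-derivatives, and $V^2\le1+r^2$. So for small $\kappa$, the frame components of $h$ with up to two $y$-derivatives, and those of $D$ with up to one, are $O(\kappa)$, uniformly in $\sigma$ and $z$.

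Consider the graph of a map $y:H\to\bbR^2$, and put $\xi_i=V\D_iy$ and $\nu=d\log V$. The tangent vectors $X_i=e_i+\xi_i^Ae_A$ have inner products
$$
\gamma_{ij}=\delta_{ij}+q(\xi_i,\xi_j)+h(X_i,X_j).
$$
The forms $\vartheta^A=e^A-\xi^A_ke^k$ span the conormal bundle. Applying them to the mean curvature vector and using \eqref{eq:warp}, we find that a spacelike graph is extremal exactly when
\begin{equation}\label{eq:Q}
\begin{split}
\gamma^{ij}\big[&V\D_{ij}y^A+2\nu_i\xi_j^A+V^{-1}\Gamma^A_{BC}\xi_i^B\xi_j^C\\
&+\nu_k\xi_k^A\,q(\xi_i,\xi_j)+\vartheta^A(D(X_i,X_j))\big]=0,
\end{split}
\end{equation}
where $\Gamma^A_{BC}$ are the Christoffel symbols of $q$. Let $L=\Delta-m$ on $H$. Since $LV=0$,
$$
L(Vy)=V\Delta y+2\nu_i\xi_i=V^{-1}\operatorname{div}(V^2\D y).
$$
We write \eqref{eq:Q} as $L(Vy)+\calR(y)=0$. The remainder has the form
$$
\calR(y)=\mathsf A^{ij}(z,y,\xi)\,V\D_{ij}y+\mathsf B(z,y,\xi),
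$$
where $\mathsf A^{ij}$, $\mathsf B$ and their first derivatives in $(y,\xi)$ are $O(\kappa+|\xi|)$.

Let $B_z\subset H$ be the unit ball about $z$, and set
$$
[y]_z=\sup_{B_z}\big(|y|+V|\D y|\big)+\|V\D^2y\|_{L^{2m}(B_z)}.
$$
When $\kappa$, $[y]_z$ and $[y']_z$ are small, the form of $\calR$ gives
\begin{equation}\label{eq:lip}
\|\calR(y)-\calR(y')\|_{L^{2m}(B_z)}\le C\big(\kappa+[y]_z+[y']_z\big)[y-y']_z.
\end{equation}
This uses the bound on $h$ only at points lying over $B_z$. By the Sobolev inequality we also have
\begin{equation}\label{eq:sob}
[f/V]_z\le C\|f\|_{W^{2,2m}(B_z)}.
\end{equation}

By a \emph{weight} we mean a smooth function $\omega>0$ on $H$ with $|\D\omega|\le m\omega$ and $\Delta\omega\le\frac m2\omega$. Positive constants are weights, and so are sums of weights. Fix
$$
\alpha=m-\tfrac12.
$$
Then $V^{-\alpha}$ is a weight, and it is integrable on $H$ because $\alpha>m-1$. Put
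$$
\|f\|_{j,\omega}=\sup_{z\in H}\,\omega(z)^{-1}\|f\|_{W^{j,2m}(B_z)},
$$
and omit $\omega$ when it equals $1$.

\begin{lem}\label{le:lin}
If $\|F\|_0<\infty$, then $Lf=F$ has a unique bounded solution $f=L^{-1}F$. For every weight $\omega$ we have $\|f\|_{2,\omega}\le C\|F\|_{0,\omega}$, where $C$ depends only on $m$.
\end{lem}

\begin{proof}
Uniqueness follows by comparison with small multiples of $V$. Let $G$ be the minimal positive Green function of $-L$, and set $f(z)=-\int G(z,\cdot)F$. Since $-L\omega\ge\frac m2\omega$, the maximum principle on an exhaustion of $H$ gives $\int G(z,\cdot)\,\omega\le\frac2m\omega(z)$. On unit balls with centers at distance at least $2$ from $z$, both $G(z,\cdot)$ and $\omega$ vary by bounded factors. Near $z$, $G(z,\cdot)$ lies in $L^{2m/(2m-1)}$. H\"older's inequality therefore gives $|f|\le C\omega\|F\|_{0,\omega}$. The interior $L^p$ estimates complete the proof.
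\end{proof}

\subsection{Existence and uniqueness of extremal graphs}

Fix four disjoint closed caps $K_1,\dots,K_4$ in $\partial H=S^{m-1}$. It is here that we need $m\ge2$. Fix smooth functions $\lambda_k\ge0$ on $\ol H$, not identically zero on $\partial H$, whose supports meet $\partial H$ only in the interior of $K_k$. Smoothness on $\ol H$ implies that $[\lambda_k]_z$ is bounded. The function
$$
\ell_k=\lambda_k-V^{-1}L^{-1}\big(L(V\lambda_k)\big)
$$
agrees with $\lambda_k$ on $\partial H$ and satisfies
\begin{equation}\label{eq:ell}
\operatorname{div}(V^2\D\ell_k)=0,\qquad [\ell_k]_z\le C.
\end{equation}
It is positive in $H$ by the maximum principle. We scale $\lambda_k$ so that $\ell_k(o)=1$.

In the Poincar\'e ball model centered at $o$, define
$$
\omega_k(z)=\int_{K_k}\left(\frac{1-|z|^2}{|z-w|^2}\right)^{\alpha}dw.
$$
The integrand is $e^{-\alpha B}$ for a Busemann function $B$. Hence $|\D\omega_k|\le\alpha\omega_k$ and $\Delta\omega_k=\alpha(\alpha-m+1)\omega_k=\frac\alpha2\omega_k$, so $\omega_k$ is a weight. Outside any neighborhood of $K_k$ in $\ol H$ we have $\omega_k\le CV^{-\alpha}$. Near an interior point of $K_k$ we have $\omega_k\ge c(1-|z|)^{-1/2}$. Thus $\omega_k$ has a positive lower bound on the support of $\lambda_k$, and
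\begin{equation}\label{eq:lam}
[\lambda_k]_z\le C\omega_k(z).
\end{equation}

Given vectors $n_1,\dots,n_4\in\bbR^2$ of length at most $2$, put $\lambda_I=\sum_{k\in I}\lambda_kn_k$.

\begin{thm}\label{th:graph}
There are constants $\kappa_0,C>0$, independent of the $n_k$, with the following property. Let $g$ be admissible and $\kappa_0$-close to $g_0$, suppose $\{y=0\}$ is extremal, and let $0<\e\le\kappa_0$. Then for each $I$ the graph of $\e\lambda_I|_{\partial H}$ bounds exactly one anchored extremal surface. It is the graph of a smooth map $y_I$, and
\begin{gather}
y_I=\e\sum_{k\in I}\ell_kn_k-V^{-1}L^{-1}\calR(y_I),\label{eq:rep}\\
[y_I]_z\le C\e,\qquad [y_{I\cup\{k\}}-y_I]_z\le C\e\,\omega_k(z).\label{eq:est}
\end{gather}
\end{thm}

\begin{proof}
For $s\in\bbR$ we look for an extremal graph $y=(0,s)+\e\lambda_I+f/V$. Let $\calR_s(y)=\calR((0,s)+y)$. This operator satisfies \eqref{eq:lip} uniformly in $s$, and $\|\calR_s(0)\|_0\le C\kappa_0$. For $\|f\|_2$ small, the extremal surface equation is equivalent to
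\begin{equation}\label{eq:fix}
f=-L^{-1}\big(\e L(V\lambda_I)+\calR_s(\e\lambda_I+f/V)\big).
\end{equation}
Choose $\rho>0$ small, and then $\kappa_0$ much smaller. By \eqref{eq:lip}, \eqref{eq:sob} and Lemma~\ref{le:lin}, the right side maps the ball $\|f\|_2\le\rho$ to itself with Lipschitz constant at most $\frac12$. Let $f_{I,s}$ be the fixed point, and $\Sigma_s$ the corresponding graph. It is spacelike, and it is smooth by elliptic regularity.

If $s_j\to s$, then a subsequence of $f_{I,s_j}$ converges in $C^1_{\rm loc}$, and weakly in $W^{2,2m}_{\rm loc}$, to a solution of \eqref{eq:fix} in the same ball. The limit must be $f_{I,s}$. Since also $|f_{I,s}|/V\le C/V$, the family is continuous on $\bbR\times\ol H$. On $\Sigma_s$ we have $|\tau|\le1$ and $|\sigma-s|\le1$, so $\ol\Sigma_s$ shrinks to $P_\pm$ as $s\to\pm\infty$.

Let $\tau_I$ be the $\tau$-component of $\e\lambda_I|_{\partial H}$. The points $P_\pm$ and the mutually disjoint sets $\partial\Sigma_s$ all lie on the hypersurface
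\begin{equation}\label{eq:acausal}
t=\arcsin\big(\cos x\,\sin\tau_I(z)\big)
\end{equation}
of $\scri$. The metric of $S^m$ is $dx^2+\cos^2x\,g_{S^{m-1}}$, so the right side has Lipschitz constant $O(\e)$, and the hypersurface is acausal. Theorem~\ref{th:unique} now shows that $\Sigma_0$ is the only anchored extremal surface with its boundary.

Write $f_I=f_{I,0}$. Equation \eqref{eq:rep} restates \eqref{eq:fix}. As $\calR(0)=0$, we have $\|f_I\|_2\le C\e$, which gives the first estimate in \eqref{eq:est}. For the second, let $J=I\cup\{k\}$ and use the weight $\omega=\omega_k+\eta$, with $\eta>0$ constant. The norm $\|f_J-f_I\|_{2,\omega}$ is finite. Subtract the two equations \eqref{eq:fix}. Since the constant in Lemma~\ref{le:lin} does not depend on the weight, \eqref{eq:lip} and \eqref{eq:lam} give
$$
\|f_J-f_I\|_{2,\omega}\le C\e+\tfrac12\|f_J-f_I\|_{2,\omega}.
$$
Absorb the last term, let $\eta\to0$, and use \eqref{eq:sob} and \eqref{eq:lam}.
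\end{proof}

\section{The counterexample}

We first recall why $\calJ\ge0$ in the static theory. By \cite{B+}, the holographic entropy cone for five regions consists of the minimal cut functions of finite graphs with nonnegative edge weights and six marked vertices $0,\dots,5$. The last vertex represents the complement of the regions. In this model $S_I$ is the least total weight of the edges leaving a set of vertices whose marked elements are exactly $\{0\}\cup I$. The next lemma is known; in the language of cut functions it is due to \v Zivn\'y, Cohen and Jeavons \cite{ZCJ}. We include a proof by the contraction method of \cite{B+}.

\begin{lem}\label{le:cut}
$\calJ\ge0$ on the holographic entropy cone.
\end{lem}

\begin{proof}
Let $\mathcal P=\{13,14,23,24,34\}$ and $\mathcal Q=\{3,4,12,134,234\}$. Define a map $\pi$ from subsets of $\mathcal P$ to subsets of $\mathcal Q$ by $\pi(\emptyset)=\emptyset$, $\pi(\mathcal P)=\mathcal Q$, and the following table.
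$$
\begin{array}{c|l|l}
|X|&X&\pi(X)\\ \hline
1&\{23\}\text{ or }\{24\}&\{234\}\\
 &\text{otherwise}&\{134\}\\ \hline
2&\{k3,k4\},\ k=1,2&\{12,k34\}\\
 &\text{otherwise}&\{134,234\}\\ \hline
3&\{1k,2k,34\},\ k=3,4&\{k,134,234\}\\
 &\text{otherwise}&\{12,134,234\}\\ \hline
4&X\supset\{14,24,34\}&\{4,12,134,234\}\\
 &\text{otherwise}&\{3,12,134,234\}
\end{array}
$$
This map preserves cardinality and inclusion. So adding one element to $X$ adds one element to $\pi(X)$, and $|\pi(X)\triangle\pi(X')|\le|X\triangle X'|$.

Choose minimizing sets $U_I$ for $I\in\mathcal P$. For a vertex $v$ let $X(v)=\{I:v\in U_I\}$, and for $J\in\mathcal Q$ let $U_J=\{v:J\in\pi(X(v))\}$. By the table, the marked elements of $U_J$ are $\{0\}\cup J$. Each edge is cut by at most as many of the $U_J$ as of the $U_I$. Summing over the edges proves the lemma.
\end{proof}

The stress tensor of $g$ is $T=\ric-\frac12Rg+\Lambda g$, with $\Lambda=-\frac12m(m+1)$. The \emph{dominant energy condition} requires $T(X,X')\ge0$ for all future directed causal vectors $X,X'$. It implies the null energy condition.

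\begin{thm}\label{th:main}
Let $m\ge2$ and $\kappa>0$. There is an admissible metric $g$ on $M=\bbR^{m+2}$, which is $\kappa$-close to $g_0$ and obeys the dominant energy condition, and there are disjoint regions $A_0,\dots,A_4$ in a smooth spacelike Cauchy surface of $\scri$, such that the following hold.
\begin{enumerate}
\item Each $A(I)$ is a ball with smooth boundary, and $\partial A(I)$ bounds exactly one anchored extremal surface $\Sigma_I$.
\item For every smooth defining function $\Omega$ of $\scri$, the limit
$$
\calJ=\lim_{\eta\to0}\ \sum_Ic_I\operatorname{Area}\big(\Sigma_I\cap\{\Omega\ge\eta\}\big)
$$
exists. It is finite, independent of $\Omega$, and strictly negative.
\end{enumerate}
\end{thm}

\begin{rem}
By (1), the $\Sigma_I$ are the surfaces which define the entropies. They satisfy the homology constraint, also in its spacelike form. Indeed, if $\tau_I$ now denotes the $\tau$-component of $y_I$ on all of $\ol H$, then \eqref{eq:acausal} defines an acausal Cauchy surface of $\ol M$ which $\Sigma_I$ divides in two. By (2) and Lemma~\ref{le:cut}, for all small $\eta$ the regulated entropy vector lies outside the holographic entropy cone, whatever the entropies of the unions not occurring in \eqref{eq:J} may be. In view of \cite{W,B+}, five is the least number of regions for which an inequality can fail.
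\end{rem}

We turn to the construction. Put $a=\frac12(\sigma+\tau)$ and $b=\frac12(\sigma-\tau)$, so that the value of $q$ at $y=0$ is $q_0=4\,da\,db$. Functions on the $y$-plane will be written in the coordinates $(a,b)$.

\begin{lem}\label{le:Phi}
There is a smooth function $\Phi$ on $\bbR^2$, with bounded Hessian and with $\Phi(0)=0$, $d\Phi(0)=0$, such that $\Phi_{aa},\Phi_{bb},\Phi_{ab}\le0$ and
\begin{equation}\label{eq:Phi}
4\Phi(1,1)+\Phi(0,2)-2\Phi(0,1)-\Phi(2,0)-2\Phi(1,2)<0.
\end{equation}
\end{lem}

\begin{proof}
Let $\beta\ge0$ be a smooth convex function which vanishes exactly on $(-\infty,0]$ and has $\beta'=1$ on $[1,\infty)$. Let $\zeta$ be smooth, compactly supported, and equal to $1$ on the disk $a^2+b^2\le10$. Set
$$
\Phi=-\zeta\,\beta(1-a)\beta(b-1)-C_1\beta(a^2+b^2-9)-C_2\,ab.
$$
On the disk, the first term is concave in each variable separately. The second term is concave everywhere, and has Hessian $-2C_1\,\mathrm{Id}$ outside the disk. So $\Phi_{aa},\Phi_{bb}\le0$ for $C_1$ large, and then $\Phi_{ab}\le0$ for $C_2$ large. Near the origin $\Phi=-C_2ab$. The last two terms contribute zero to \eqref{eq:Phi}, and the first contributes $-\beta(1)^2$.
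\end{proof}

The function $\Phi$ is modeled on a submodular function of four Boolean variables which was shown in \cite{ZCJ} not to be a minimal cut function. Time dependence is essential here: for a concave function of $\sigma=a+b$ alone, the left side of \eqref{eq:Phi} is nonnegative.

In the coordinates $(a,b)$, define
$$
Y_I=\Big(\sum_{k\in I\cap\{1,2\}}\ell_k,\ \sum_{k\in I\cap\{3,4\}}\ell_k\Big).
$$
At $o$, the sum $\sum c_I\Phi(Y_I)$ is the left side of \eqref{eq:Phi}. We may therefore fix a smooth function $\chi\ge0$ on $H$, supported within distance $\frac12$ of $o$, such that
\begin{equation}\label{eq:chi}
\int_H\chi\sum_Ic_I\Phi(Y_I)=-1.
\end{equation}
Fix also a smooth function $\psi:\bbR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

The metric depends on three small parameters $0<\e\le\mu\le\delta$, to be chosen in the order $\delta,\mu,\e$. Constants, including those implicit in $O(\cdot)$, will not depend on them. We begin with a dilute static star (an Einstein cluster),
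\begin{gather*}
g_\mu=-U^2dt^2+F^{-1}dr^2+r^2g_{S^m},\\
F=1+r^2-\frac{\mu}{r^{m-1}}\int_0^r\psi(s)s^m\,ds,\qquad
U^2=F\exp\Big(-\mu\int_r^\infty\frac{s\psi(s)}{F(s)}\,ds\Big).
\end{gather*}
To this we add a perturbation supported in a thin neighborhood of a compact piece of $\{y=0\}$:
\begin{equation}\label{eq:g}
\begin{gathered}
g=g_\mu+\frac2m\,\phi\,\big(g_H-(m-1)V^2q\big),\\
\phi=\delta\e^2\chi(z)\,\Psi(y/\e),\qquad \Psi(Y)=\psi(\mu\log|Y|)\,\Phi(Y).
\end{gathered}
\end{equation}

\begin{lem}\label{le:dec}
If $\delta$ is small, and $\e$ is small enough in terms of $\mu$, then $g$ is admissible and obeys the dominant energy condition. Moreover $g_\mu$ is $C\mu$-close to $g_0$, $g$ is $C\delta$-close to $g_0$, and $\{y=0\}$ is extremal for $g$.
\end{lem}

\begin{proof}
The metric $g_\mu$ is smooth, and is Schwarzschild--anti-de Sitter for $r\ge2$. The tensor $g_\mu-g_0$ and its first two derivatives are $O(\mu(1+r)^{-m-1})$, so $g_\mu$ is $C\mu$-close to $g_0$. Since $U^2\le F\le1+r^2$, we have $g_\mu\ge g_0$ as quadratic forms. For $r\le1$ we even have $g_\mu\ge g_0+c\mu\,dt^2$, with $c>0$.

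The stress tensor $T_\mu$ of $g_\mu$ is diagonal. Its density $\varrho$ and radial pressure $p_r$ are given by
$$
\varrho=\frac{m}{2r^m}\big(r^{m-1}(1-F)\big)'-\Lambda=\frac m2\mu\psi,\qquad
\varrho+p_r=\frac{mF}{2r}\Big(\log\frac{U^2}F\Big)'=\frac m2\mu\psi.
$$
Thus $p_r=0$, and the conservation law gives the tangential pressure $\varrho\,rU'/(mU)$. For $r\le2$ we have $|rU'/U|\le\frac45+O(\mu)$, so this pressure is at most $\varrho/2$ in absolute value. Hence $g_\mu$ obeys the dominant energy condition, and for $r\le1$ its future directed causal vectors satisfy
\begin{equation}\label{eq:strict}
T_\mu(X,X')\ge c\mu|X||X'|.
\end{equation}

Since $|\Phi|\le C|Y|^2$ and $|d\Phi|\le C|Y|$,
$$
\hess\Psi=\psi(\mu\log|Y|)\hess\Phi+O(\mu).
$$
Therefore
\begin{equation}\label{eq:phi2}
-C\delta\le\phi_{aa},\,\phi_{bb},\,\phi_{ab}\le C\delta\mu.
\end{equation}
Write $o(1)$ for quantities which tend uniformly to zero as $\e\to0$ with $\delta,\mu$ fixed. On the support of $\phi$ we have $|y|\le\e\exp(2/\mu)=o(1)$, and hence $r<1$. The function $\phi$, its first derivatives, and all its second derivatives other than those in \eqref{eq:phi2} are $o(1)$. So for small $\e$ the metric $g$ is $C\delta$-close to $g_0$, and its causal vectors are $g_0$-causal.

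The Einstein tensor is affine in the second derivatives of the metric. It follows that
$$
T=T_\mu+E+O(\delta\mu)+o(1),
$$
where $E$ is the linearized Einstein tensor of the perturbation, computed with $g_0$ frozen at $(0,z)$ and with $\phi$ regarded as a function of $y$ alone. Let $\hat q=V(z)^2q_0$. For functions $w_1,w_2$ of $y$, the perturbation $2w_1\hat q+2w_2g_{\bbR^m}$ of the flat metric $\hat q+g_{\bbR^m}$ has linearized Einstein tensor
$$
m\big((\Box w_2)\hat q-\hess w_2\big)+\big(\Box w_1+(m-1)\Box w_2\big)g_{\bbR^m},
$$
by the warped product formulas. In \eqref{eq:g} we have $w_2=\phi/m$ and $w_1=-(m-1)w_2$, so
$$
E=-\phi_{aa}\,da^2-\phi_{bb}\,db^2+2\phi_{ab}\,da\,db.
$$
On the support of $\phi$, a future directed $g$-causal vector $X$ satisfies $da(X)\ge-o(1)|X|$ and $db(X)\le o(1)|X|$. It also lies within $o(1)|X|$ of a $g_\mu$-causal vector. By \eqref{eq:strict} and \eqref{eq:phi2},
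$$
T(X,X')\ge\big(c\mu-C\delta\mu-o(1)\big)|X||X'|
$$
there. This is nonnegative if $C\delta<c/2$ and $\e$ is small. Elsewhere $g=g_\mu$.

Finally, $\{y=0\}$ is the fixed point set of the isometry $(t,x)\mapsto(-t,-x)$ of $g_\mu$, so it is totally geodesic for $g_\mu$. Since $\phi$ and $d\phi$ vanish on it, the same is true for $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We take the metric \eqref{eq:g}, and begin by specifying the regions. Choose a smooth function $v:\partial H\to[-1,1]$ equal to $1$ on $K_1\cup K_2$ and to $-1$ on $K_3\cup K_4$. Choose a smooth compactly supported function $j$ with $j(\sigma)=\sigma$ near $0$ and $|j'|\le1$. Away from the lines $x=\pm\frac\pi2$, the metric of $\scri$ is conformal to $q+g_{S^{m-1}}$. So if $\sup|j|$ is small in terms of $\mu$, the hypersurface
$$
\tau=(1-\mu)\,v(z)\,j(\sigma)
$$
is spacelike. It agrees with $t=0$ for large $|\sigma|$, and together with $P_\pm$ it forms a smooth Cauchy surface of $\scri$. In this surface let
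$$
A_0=\{\sigma\le0\}\cup\{P_-\},\qquad A_k=\{0<\sigma\le\e\lambda_k(z)\},\quad k=1,\dots,4.
$$
For small $\e$, $A(I)$ is a ball whose boundary is the graph of $\e\lambda_I|_{\partial H}$, where, in the coordinates $(\tau,\sigma)$,
$$
n_1=n_2=(1-\mu,1),\qquad n_3=n_4=(-1+\mu,1).
$$
Lemma~\ref{le:dec} and Theorem~\ref{th:graph} now give (1), with $\Sigma_I$ the graph of $y_I$.

The area density of a graph, relative to $g_H$, is $\calA(z,y,\xi)=\sqrt{\det\gamma_{ij}}$. Its second derivatives in $(y,\xi)$ are bounded near $(0,0)$, uniformly in $z$. Its first derivatives vanish at $(0,0)$, by the reflection symmetry of $g_\mu$ and because $\phi=O(|y|^2)$. Let $\calA_I(z)$ be the density of $\Sigma_I$. By \eqref{eq:est},
\begin{equation}\label{eq:dens}
|\calA_I(z)-\calA_J(z)|\le C\e\,[y_I-y_J]_z.
\end{equation}
Passing from $g_0$ to $g_\mu$ changes the second derivatives of $\calA$ by $O(\mu)$. Passing from $g_\mu$ to $g$ adds $\phi\,(1+O(\mu))$ to the density of $\Sigma_I$. Also $\Psi(y_I/\e)=\Phi(y_I/\e)$ for small $\mu$, since $y_I/\e$ is bounded. Hence
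\begin{equation}\label{eq:exp}
\calA_I=\calA(z,0,0)+\tfrac12V^2q_0(\D_iy_I,\D_iy_I)+\delta\e^2\chi\,\Phi(y_I/\e)+O(\mu\e^2).
\end{equation}
We shall use the following identities, which are read off from \eqref{eq:J}:
\begin{equation}\label{eq:bal}
\sum_Ic_I=0,\qquad\sum_{I\ni k}c_I=0\quad(1\le k\le4),\qquad
\sum_{I\ni k,l}c_I=0\quad(k\le2<l).
\end{equation}

We next show that the limit in (2) exists. Partition $H$ into four sectors $H_1,\dots,H_4$, each a union of rays from $o$, so that the closure of $H_k$ misses $K_l$ for $l\ne k$. By \eqref{eq:est},
\begin{equation}\label{eq:pair}
[y_I-y_{I\cap\{k\}}]_z\le C\e V^{-\alpha}\qquad\text{on }H_k.
\end{equation}
By \eqref{eq:dens} and \eqref{eq:bal}, each of the sums $\sum_{I\ni k}c_I\calA_I$ and $\sum_{I\not\ni k}c_I\calA_I$ is $O(\e^2V^{-\alpha})$ on $H_k$, and so is integrable there. In particular,
\begin{equation}\label{eq:dom}
\Big|\sum_Ic_I\calA_I\Big|\le C\e^2V^{-\alpha}\qquad\text{on }H.
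\end{equation}

The function $\log(V\Omega)$ is smooth up to $\scri$ near the surfaces. So along rays from $o$, the derivative of $\log\Omega(y_I(z),z)$ tends uniformly to $-1$. For small $\eta$, the cutoff $\Omega=\eta$ on $\Sigma_I$ therefore occurs at one point of each ray, where $V$ is comparable to $1/\eta$. By \eqref{eq:pair}, on a ray in $H_k$ the cutoff points for $I$ and for $I\cap\{k\}$ are a distance $O(\eta^\alpha)$ apart. Replacing the former by the latter changes the area by $O(\eta^{\alpha-m+1})=O(\eta^{1/2})$. After this replacement, the terms of each of the two integrable sums above have a common domain in $H_k$. Letting $\eta\to0$, we obtain
\begin{equation}\label{eq:int}
\calJ=\int_H\sum_Ic_I\calA_I,
\end{equation}
which is finite and independent of $\Omega$.

It remains to determine the sign. We apply \eqref{eq:lip} with $y'=0$. The $L^{2m}$ norm of $\calR(y_I)$ is $O(\delta\e)$ on every unit ball. It is $O(\mu\e)$ on unit balls which miss the support of $\chi$, since $g=g_\mu$ over those. Let $\mathbf 1$ be the characteristic function of the ball of radius $3$ about $o$, and put
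$$
W_I=-\e^{-1}V^{-1}L^{-1}\big(\mathbf 1\,\calR(y_I)\big).
$$
Lemma~\ref{le:lin}, with the weight $V^{-\alpha}$, gives
\begin{equation}\label{eq:W}
V|W_I|+V|\D W_I|\le C\delta V^{-\alpha}.
\end{equation}
In the coordinates $(a,b)$, the vectors $n_1,n_2$ equal $(1,0)+O(\mu)$, and $n_3,n_4$ equal $(0,1)+O(\mu)$. So \eqref{eq:rep} and Lemma~\ref{le:lin}, with the weight $1$, give
$$
[\,y_I/\e-Y_I-W_I\,]_z\le C\mu.
$$

We substitute this into \eqref{eq:exp} and sum with the coefficients $c_I$. The term $\calA(z,0,0)$ drops out. So does the term quadratic in $Y_I$, by the last identity in \eqref{eq:bal}, because
$$
q_0(\D_iY_I,\D_iY_I)=4\sum_{\substack{k,l\in I\\ k\le2<l}}\langle\D\ell_k,\D\ell_l\rangle.
$$
What remains is
$$
\e^{-2}\sum_Ic_I\calA_I=\sum_Ic_I\big(V^2q_0(\D_iY_I,\D_iW_I)+\delta\chi\,\Phi(Y_I)\big)+O(\delta^2V^{-2\alpha})+\mathcal E,
$$
with $|\mathcal E|\le C\mu$. All other terms in this equation are $O(V^{-\alpha})$, by \eqref{eq:ell}, \eqref{eq:dom} and \eqref{eq:W}. Hence $|\mathcal E|\le C\min(\mu,V^{-\alpha})$.

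By \eqref{eq:ell}, $V^2q_0(\D_iY_I,\D_iW_I)$ is the divergence of the vector field $V^2q_0(\D Y_I,W_I)$. By \eqref{eq:W}, the flux of this field through a large sphere about $o$ is $O(V^{m-1-\alpha})$, which tends to zero. So this term integrates to zero. From \eqref{eq:chi} and \eqref{eq:int} we conclude that
$$
\e^{-2}\calJ\le-\delta+C\delta^2+C\int_H\min(\mu,V^{-\alpha}).
$$
The integral tends to zero with $\mu$, by dominated convergence. Choose $\delta$ so small that $C\delta^2<\delta/4$, that Lemma~\ref{le:dec} applies, and that the metric it provides is $\min(\kappa,\kappa_0)$-close to $g_0$. Then choose $\mu$ so that the last term is less than $\delta/4$. Finally choose $\e$ as required by Lemma~\ref{le:dec} and by the construction of the regions. This gives $\calJ\le-\frac12\delta\e^2<0$.
\end{proof}

We end by noting the scope of Theorem~\ref{th:main}. It shows that the null energy condition, and even the dominant energy condition, does not imply the static inequalities. The stress tensor of \eqref{eq:g} is not derived from a particular matter Lagrangian, and the regions are adjacent subsets of one boundary component. We do not decide whether the inequalities hold for vacuum spacetimes, or when each region is an entire component of the conformal boundary.

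\end{document}
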